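\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{A weak columnar defect does not pin a directed polymer in three or more transverse dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a directed polymer in a random environment in $d\geq 3$ transverse dimensions is not pinned by a weakly attractive line, however strong the disorder. The result covers random walk polymers in $\R^d$ with a general class of step densities, the Brownian polymer, and the KPZ equation with spatially smooth noise. We also prove it at zero temperature, for a last-passage model with Gaussian, exponential or more general weights. The main estimate bounds the disorder-averaged $k$-point density of the polymer by $2^{dk}$ times the maximum of a Gaussian one.
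\end{abstract}

\section{Introduction}

We consider a directed polymer that feels both a random environment and an attractive line. A path is a sequence $\gamma=(\gamma_0,\ldots,\gamma_n)$ in $\R^d$ with $\gamma_0=0$. Given $V:\R^d\to\R$, its elastic energy is
\[
\cV(\gamma)=\sum_{t=1}^n V(\gamma_t-\gamma_{t-1})\ .
\]
The environment is a sequence $(M_t)_{t\geq1}$ of independent, locally finite random measures on $\R^d$, each with a translation invariant law. The standard example is $M_t(dx)=e^{\beta W_t(x)}dx$, where the $W_t$ are i.i.d.\ stationary fields and $\beta$ is the inverse temperature. Another is a randomly shifted copy of $\Z^d$ with i.i.d.\ masses at its sites.

The defect is an integrable Borel function $U:\R^d\to[0,1]$ with $\|U\|_1>0$, for instance the indicator of a ball. For $\e\geq0$ set
\[
N(\gamma)=\sum_{t=1}^nU(\gamma_t)\ ,\qquad Z_n^\e=\int e^{-\cV(\gamma)+\e N(\gamma)}\prod_{t=1}^nM_t(d\gamma_t)\ ,\qquad F_n^\e=\log Z_n^\e\ .
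\]
We assume that $0<Z_n^0<\infty$ almost surely, and we write $\mu_n^\e$ for the Gibbs probability measure on paths. In the point-to-point model, $M_n$ is replaced by a unit mass at a deterministic point and the term $t=n$ is left out of $N$.

\begin{definition}\label{def:ec}
The pinning free energy and the critical strength of the defect are
\[
g(\e)=\limsup_{n\to\infty}\frac1n\,\E\,(F_n^\e-F_n^0)\ ,\qquad \e_c=\sup\{\e\geq0: g(\e)=0\}\ .
\]
\end{definition}

The question is whether
\begin{equation}\label{eq:question}
\e_c>0\ .
\end{equation}
It arose in the study of surface growth with a local inhomogeneity \cite{WT}, of the exclusion process with a slow bond \cite{JL}, and of flux lines in superconductors \cite{TL,BK,HN}. Let $\chi$ and $\xi$ be the fluctuation and transversal exponents. An unpinned polymer should collect about $\e n^{1-d\xi}$ from the defect, and this competes with fluctuations of order $n^\chi$. The case $d=1$ is marginal, and the prediction of \cite{TL,BK,HN} is that \eqref{eq:question} holds for $d\geq2$.

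Rigorous work has concentrated on $d=1$; see \cite{BSSV,AY}. There Basu, Sidoravicius and Sly \cite{BSS} showed that an arbitrarily weak defect changes the time constant of exponential and Poissonian last-passage percolation. For $d\geq3$ and $\beta$ so small that the quenched and annealed free energies agree, \eqref{eq:question} follows from Jensen's inequality and transience of the walk. That argument says nothing at low temperature, which is the regime the prediction concerns. We are not aware of an earlier proof of \eqref{eq:question} in that regime in any dimension $d\geq2$. Here we give one for all $d\geq3$.

\subsection{Assumptions and main results}

We need an upper bound on the curvature of the elastic energy.

\begin{assumption}\label{as:V}
$V$ is $C^2$, and there is $A>0$ such that $\nabla^2V\leq A\,\mathrm{Id}$ everywhere.
\end{assumption}

Neither convexity nor symmetry is required. If $e^{-V}$ is the convolution of any step distribution with a Gaussian of covariance $\sigma^2\mathrm{Id}$, then the assumption holds with $A=\sigma^{-2}$. Below, $\zeta(s)=\sum_{j\geq1}j^{-s}$.

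\begin{theorem}\label{thm:positive}
Let $d\geq3$ and let Assumption~\ref{as:V} hold. Suppose that
\[
r:=(e^\e-1)\,\|U\|_1\Big(\frac{2A}{\pi}\Big)^{d/2}\zeta(d/2)<1\ .
\]
Then for every environment as above and every $n$,
\[
\E\exp(F_n^\e-F_n^0)\leq\frac1{1-r}\ .
\]
In the point-to-point model the same holds with $\sum_{k\geq0}(k+1)^{1+d/2}r^k$ on the right. In both cases $\e_c$ is bounded below by a positive number that does not depend on the law of the environment.
\end{theorem}

We turn to continuous time. Let $\Xi$ be a white noise or a unit rate Poisson process on $\R_+\times\R^d$, and let $\phi$ be a bounded, compactly supported Borel function on $\R^d$. The Brownian polymer \cite{CY,MSZ} has partition function
\[
Z_n^\e=\int e^{\beta H(\gamma)+\e N(\gamma)}\,\mathsf W(d\gamma)\ ,
\]
where $\mathsf W$ is Wiener measure, $n>0$ is real, and
\[
H(\gamma)=\int_0^n\!\!\int\phi(x-\gamma_t)\,\Xi(dt,dx)\ ,\qquad N(\gamma)=\int_0^nU(\gamma_t)\,dt\ .
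\]

\begin{theorem}\label{thm:brownian}
Let $d\geq3$ and $\e_0=\frac{\pi(d-2)}{2d}\|U\|_1^{-2/d}$. For every $\beta$, every $n$ and every $\e<\e_0$, the Brownian polymer satisfies
\[
\E\exp(F_n^\e-F_n^0)\leq\frac1{1-\e/\e_0}\ .
\]
In particular $\e_c\geq\e_0$ at every temperature.
\end{theorem}

Our last model is at zero temperature. Let $(\Pi_t)_{t\geq1}$ be i.i.d.\ stationary simple point processes on $\R^d$, almost surely non-empty, with finite intensity $\rho$. Poisson processes and uniformly shifted copies of $\Z^d$ are examples. Given these layers, attach i.i.d.\ weights $\omega(t,x)$ to the points $x\in\Pi_t$. A path is \emph{admissible} if $\gamma_t\in\Pi_t$ for $1\leq t\leq n$. The last-passage time is
\begin{equation}\label{eq:lpp}
T_n^\e=\max_{\gamma\text{ admissible}}\big(H(\gamma)+\e N(\gamma)\big)\ ,\qquad H(\gamma)=\sum_{t=1}^n\omega(t,\gamma_t)-\cV(\gamma)\ .
\end{equation}
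In Definition~\ref{def:ec} it takes the place of $F_n^\e$.

\begin{assumption}\label{as:weights}
There are positive constants $c,C,K,\theta$ with the following properties. First, $V(v)\geq c|v|-C$ for all $v$. Second, $\E e^{\theta|\omega|}<\infty$ and the weights have a density $f$ with
\begin{equation}\label{eq:density}
f(u)\leq e^{Kb(1+|u|)}f(u+b)\qquad\text{for all }u\in\R,\ b\in[0,1]\ .
\end{equation}
\end{assumption}

Gaussian and exponential weights satisfy the second condition. Under this assumption,
\begin{equation}\label{eq:finite}
\E\sum_{\gamma\text{ admissible}} e^{\theta H(\gamma)}=\Big(\rho\,\E e^{\theta\omega}\int e^{-\theta V}\Big)^n<\infty\ ,
\end{equation}
so the maximum in \eqref{eq:lpp} is almost surely attained. The maximizer $\gamma^\e$ is almost surely unique because the weights have a density.

\begin{theorem}\label{thm:zero}
Let $d\geq3$, let Assumptions~\ref{as:V} and~\ref{as:weights} hold, and suppose that $U$ vanishes outside a ball $B$. There is $s>0$ such that for all $\e\in[0,s]$ and all $n$,
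\[
\E\exp\big(s\,\#\{1\leq t\leq n:\gamma_t^\e\in B\}\big)\leq2\qquad\text{and}\qquad \E\exp(T_n^\e-T_n^0)\leq2\ .
\]
In particular $\e_c\geq s$.
\end{theorem}

Strong defects do pin the polymer, by a standard argument. Together with the next proposition, the three theorems therefore give a depinning transition at some $\e_c\in(0,\infty)$.

\begin{proposition}\label{prop:strong}
Suppose that $U$ is bounded away from zero near the origin. Then $\e_c<\infty$ in each of the following models, with free endpoint.
\begin{enumerate}
\item The polymer with $M_t(dx)=e^{\beta W_t(x)}dx$, if $V$ is continuous, $e^{-V}$ is integrable, and $W_1(0)$ and $e^{\beta W_1(0)}$ have finite means.
\item The Brownian polymer.
\item The model of Theorem~\ref{thm:zero}, if $\E\,\mathrm{dist}(0,\Pi_1)^2<\infty$.
\end{enumerate}
\end{proposition}

Our argument resembles in one respect the proof by Auffinger and Damron \cite{AD,AD2} of the relation $\chi=2\xi-1$, which followed work of Chatterjee \cite{Chatterjee}. They compare a polymer with a transversally displaced copy. The copy has the same law, and an upper bound on curvature limits the price of bending one into the other. A comparison of this kind already appears in \cite{LNP}. We displace the polymer at all of its visits to the defect at once. If two consecutive visits are a time $\Delta$ apart, there is a volume $\Delta^{d/2}$ of displacements with bounded curvature cost, and they all compete for the same unit of Gibbs mass. This produces a factor $\Delta^{-d/2}$, which is summable when $d\geq3$.

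Two difficulties have to be overcome. For non-quadratic $V$, the cost of a displacement has a linear term, which depends on the path and which we cannot estimate. We absorb it into an auxiliary elastic energy. At zero temperature there is no Gibbs mass to share. There we raise the weights at the visits, and we splice paths to show that the displaced polymer then solves the auxiliary problem.

Several ingredients come from elsewhere. Invariance of the environment under shears is the statistical tilt symmetry of \cite{SVBO}. Bakhtin and Dow \cite{BD} used it with non-quadratic elastic energies to prove differentiability of the shape function. The auxiliary energy is modeled on the sup-convolutions and touching paraboloids of the Alexandrov--Bakelman--Pucci method \cite{CC}. Summing over visit times is the usual expansion for a pinning model.

\begin{remark}
Let $\eta$ be the spatial convolution of white noise with a smooth $\phi$, and let $h^\e$ be the Hopf--Cole solution of
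\[
\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\eta+\e U(x)\ ,\qquad h(0,\cdot)=0\ .
\]
By the Feynman--Kac formula and time reversal, Theorem~\ref{thm:brownian} applied to translates of $U$ gives $\E e^{h^\e(t,x)-h^0(t,x)}\leq(1-\e/\e_0)^{-1}$ for all $t$, $x$ and $\beta$. So a weak localized source does not change the speed of growth, even at strong coupling.
\end{remark}

\begin{remark}
Suppose that Theorem~\ref{thm:positive} or~\ref{thm:brownian} applies at $2\e$. Then $F_n^\e-F_n^0$ is bounded in $L^2$. For any event $\mathcal A$ concerning the path and the environment, we have $\mu_n^\e(\mathcal A)\leq\mu_n^0(e^{\e N}\one_{\mathcal A})$ and $\mu_n^0(\mathcal A)\leq\mu_n^\e(\mathcal A)Z_n^\e/Z_n^0$. By the Cauchy--Schwarz inequality, each of $\E\mu_n^\e(\mathcal A)$ and $\E\mu_n^0(\mathcal A)$ is at most a constant times the square root of the other. In this sense a weak defect changes neither $\chi$ nor $\xi$.
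\end{remark}

\begin{remark}
We do not settle the case $d=2$. Theorem~\ref{thm:positive} allows the environment to be trivial, so it cannot hold there as stated; see Remark~\ref{rem:low} for what the proof gives. We also do not treat the nearest neighbor model on a fixed copy of $\Z^d$, because the argument uses arbitrarily small translations.
\end{remark}

Section~\ref{sec:positive} contains the bound on $k$-point densities and the proofs of Theorems~\ref{thm:positive} and~\ref{thm:brownian}. Theorem~\ref{thm:zero} is proved in Section~\ref{sec:zero}, and Proposition~\ref{prop:strong} in Appendix~\ref{app}.

\section{Proof of $\e_c>0$ at positive temperature}\label{sec:positive}

The following inequality is used both here and in the next section.

\begin{lemma}\label{lem:square}
Let $\langle\cdot,\cdot\rangle$ be an inner product on $\R^m$, with norm $\|\cdot\|$. Suppose that $\psi:\R^m\to\R$ and $p\in\R^m$ satisfy $\psi(v)\leq\psi(0)+\langle p,v\rangle+\frac12\|v\|^2$ for all $v$. Then for all $w,y\in\R^m$,
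\[
\psi(w-y)-\|y\|^2\leq\psi(0)-\|w\|^2+\tfrac12\|p+2w\|^2\ .
\]
\end{lemma}

\begin{proof}
With $v=w-y$, the left side is at most
\[
\psi(0)+\langle p,v\rangle+\tfrac12\|v\|^2-\|w-v\|^2=\psi(0)-\|w\|^2+\langle p+2w,v\rangle-\tfrac12\|v\|^2\ .
\]
The last two terms add up to at most $\frac12\|p+2w\|^2$.
\end{proof}

\subsection{Comparison with displaced copies}

We first work in a general setting. Let $\mathcal Y$ be a standard Borel space, fix an inner product on $\R^m$, and write $|E|$ for the usual Lebesgue measure of $E\subseteq\R^m$. Let $\cV:\mathcal Y\times\R^m\to\R$ and $p:\mathcal Y\times\R^m\to\R^m$ be deterministic measurable functions such that
\begin{equation}\label{eq:semiconcave}
\cV(\eta,x+v)\leq\cV(\eta,x)+\langle p(\eta,x),v\rangle+\tfrac12\|v\|^2\qquad\text{for all }\eta,x,v\ .
\end{equation}

\begin{proposition}\label{prop:abstract}
Let $\Lambda$ be a random $\sigma$-finite measure on $\mathcal Y\times\R^m$ whose law is invariant under translations of the second coordinate. Suppose that $Z=\int e^{-\cV}d\Lambda\in(0,\infty)$ almost surely, and let $d\mu=Z^{-1}e^{-\cV}d\Lambda$. For every Borel set $E\subseteq\R^m$,
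\[
\E\,\mu(\mathcal Y\times E)\leq|E|\,\Big(\int_{\R^m}e^{-2\|y\|^2}dy\Big)^{-1}\ .
\]
\end{proposition}

\begin{proof}
The partition function of the copy displaced by $y$ is
\[
Z(y)=\int e^{-\cV(\eta,x-y)}\,\Lambda(d\eta,dx)\in(0,\infty]\ .
\]
For $a\in\R^m$ define the auxiliary energy and partition function
\[
\widetilde\cV_a(\eta,x)=\cV(\eta,a)-\|x-a\|^2+\tfrac12\|p(\eta,a)+2(x-a)\|^2\ ,\qquad \widetilde Z_a=\int e^{-\widetilde\cV_a}\,d\Lambda\ .
\]
Lemma~\ref{lem:square}, with $\psi(v)=\cV(\eta,a+v)$ and $w=x-a$, gives $\widetilde\cV_a(\eta,x)\geq\cV(\eta,x-y)-\|y\|^2$. Hence
\begin{equation}\label{eq:auxiliary}
\widetilde Z_a\leq e^{\|y\|^2}Z(y)\qquad\text{for all }a,y\in\R^m\ .
\end{equation}
Taking $y=0$ shows that $\widetilde Z_a$ is finite, and it is positive because $\Lambda\neq0$. Since \eqref{eq:auxiliary} holds for all $y$ simultaneously, we may use it under the integral sign with $y=x-a$:
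\[
1=\int\frac{e^{-\widetilde\cV_a(\eta,x)}}{\widetilde Z_a}\,\Lambda(d\eta,dx)
\geq\int\frac{e^{-\cV(\eta,a)}}{Z(x-a)}\,e^{-\frac12\|p(\eta,a)+2(x-a)\|^2}\,\Lambda(d\eta,dx)\ .
\]
Integrate over $a\in E$, and for each $(\eta,x)$ substitute $y=x-a$. By Tonelli's theorem,
\[
|E|\geq\int_{\R^m}\bigg[\frac1{Z(y)}\int\one_E(x-y)\,e^{-\cV(\eta,x-y)}\,e^{-\frac12\|p(\eta,x-y)+2y\|^2}\,\Lambda(d\eta,dx)\bigg]dy\ .
\]
For fixed $y$, the image of $\Lambda$ under $(\eta,x)\mapsto(\eta,x-y)$ has the law of $\Lambda$. Taking expectations, we obtain
\[
|E|\geq\int_{\R^m}\E\int\one_E(x)\,e^{-\frac12\|p(\eta,x)+2y\|^2}\,\mu(d\eta,dx)\,dy\ .
\]
Now integrate in $y$ first. The result is $\int e^{-2\|y\|^2}dy$, whatever the value of $p(\eta,x)$.
\end{proof}

\subsection{Upper bound on the $k$-point density}\label{sec:kpoint}

Fix times $0=t_0<t_1<\cdots<t_k\leq t_{k+1}=n$, with $t_k<n$ in the point-to-point model, and let $\Delta_i=t_i-t_{i-1}$. The \emph{trace} of a path is
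\[
X(\gamma)=(\gamma_{t_1},\ldots,\gamma_{t_k})\in\R^{dk}\ .
\]
Put $\kappa(\Delta)=(2A/(\pi\Delta))^{d/2}$, where $A=1$ for the Brownian polymer.

\begin{proposition}\label{prop:kpoint}
Let $d\geq1$. For the discrete time polymer with free endpoint under Assumption~\ref{as:V}, and for the Brownian polymer,
\[
\E\,\mu_n^0(X\in E)\leq|E|\prod_{i=1}^k\kappa(\Delta_i)\qquad\text{for all Borel }E\subseteq\R^{dk}\ .
\]
In the point-to-point model the product is replaced by $\kappa(n)^{-1}\prod_{i=1}^{k+1}\kappa(\Delta_i)$.
\end{proposition}

\begin{proof}
Consider first discrete time and a free endpoint. For $x=(x_1,\ldots,x_k)\in\R^{dk}$, let $Lx$ be the path that equals $0$ at time $0$, equals $x_i$ at time $t_i$, is affine in between, and is constant after $t_k$. Write $\hat x_i=x_i-x_{i-1}$, with $x_0=0$, and set
\begin{equation}\label{eq:norm}
\|x\|^2=A\sum_{t=1}^n|(Lx)_t-(Lx)_{t-1}|^2=A\sum_{i=1}^k\frac{|\hat x_i|^2}{\Delta_i}\ .
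\end{equation}
Every path is uniquely of the form $\eta+Lx$, with $X(\eta)=0$ and $x$ its trace. In these coordinates \eqref{eq:semiconcave} follows from Assumption~\ref{as:V} and Taylor's formula, with $p$ the gradient in $x$ for the inner product of \eqref{eq:norm}.

Take $\Lambda=M_1\otimes\cdots\otimes M_n$. A translation of $x$ translates each $M_t$ by a deterministic vector. The $M_t$ are independent and stationary, so the law of $\Lambda$ is preserved. Proposition~\ref{prop:abstract} applies, and
\[
\int e^{-2\|y\|^2}dy=\prod_{i=1}^k\int_{\R^d}e^{-2A|u|^2/\Delta_i}\,du=\prod_{i=1}^k\kappa(\Delta_i)^{-1}\ .
\]

In the point-to-point model, let $Lx$ return affinely to $0$ at time $n$. Then the endpoint is not moved, and \eqref{eq:norm} acquires the term $A|x_k|^2/\Delta_{k+1}$. By the convolution identity for Gaussian densities, the integral becomes $\kappa(n)\prod_{i=1}^{k+1}\kappa(\Delta_i)^{-1}$.

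Under Wiener measure, $x=X(\gamma)$ and $\eta=\gamma-Lx$ are independent. The density of $x$ is proportional to $e^{-\|x\|^2/2}$, where $\|x\|^2=\sum_i|\hat x_i|^2/\Delta_i$. Let $Q$ be the law of $\eta$, choose a jointly measurable version of $H$, and take
\[
\cV(\eta,x)=\tfrac12\|x\|^2\ ,\qquad p(\eta,x)=x\ ,\qquad\Lambda(d\eta,dx)=e^{\beta H(\eta+Lx)}\,Q(d\eta)\,dx\ .
\]
The map $(t,u)\mapsto(t,u+(Ly)_t)$ preserves Lebesgue measure, and therefore the law of $\Xi$. So the law of $\Lambda$ is translation invariant, and Proposition~\ref{prop:abstract} applies again.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:positive} and~\ref{thm:brownian}}

In both theorems $\exp(F_n^\e-F_n^0)=\mu_n^0(e^{\e N})$. If its mean is bounded in $n$, then $g(\e)=0$ by Jensen's inequality.

\subsubsection{Discrete time}

Since $0\leq U\leq1$, we have $e^{\e U}\leq1+(e^\e-1)U$. Expanding the product over $t$ gives
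\begin{equation}\label{eq:expansion}
\E\,\mu_n^0(e^{\e N})\leq\sum_{k\geq0}(e^\e-1)^k\sum_{t_1<\cdots<t_k}\E\,\mu_n^0\Big(\prod_{i=1}^kU(\gamma_{t_i})\Big)\ .
\end{equation}
For a free endpoint, Proposition~\ref{prop:kpoint} bounds the last expectation by $\|U\|_1^k\prod_{i\leq k}\kappa(\Delta_i)$. Summing over each $\Delta_i\geq1$ shows that the $k$-th term is at most $r^k$.

In the point-to-point model, some index $j\leq k+1$ has $\Delta_j\geq n/(k+1)$, and so $\kappa(\Delta_j)/\kappa(n)\leq(k+1)^{d/2}$. The times are determined by $j$ and the other $k$ gaps. Hence the $k$-th term is at most $(k+1)^{1+d/2}r^k$. This proves Theorem~\ref{thm:positive}. \qed

\begin{remark}\label{rem:low}
For a free endpoint and any $\lambda>0$, we may insert the factor $e^{\lambda(n-t_k)}\geq1$ in \eqref{eq:expansion}. It follows that $g(\e)\leq\lambda$ whenever $(e^\e-1)\|U\|_1\sum_{\Delta\geq1}\kappa(\Delta)e^{-\lambda\Delta}<1$. For small $\e$ this gives $g(\e)\leq C\e^2$ if $d=1$ and $g(\e)\leq e^{-c/\e}$ if $d=2$, uniformly in the environment.
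\end{remark}

\subsubsection{Continuous time}

Here
\[
\E\,\mu_n^0(e^{\e N})=\sum_{k\geq0}\e^k\int_{0<t_1<\cdots<t_k<n}\E\,\mu_n^0\Big(\prod_{i=1}^kU(\gamma_{t_i})\Big)\,dt_1\cdots dt_k\ .
\]
Let $\tau=\frac2\pi\|U\|_1^{2/d}$, so that $\|U\|_1\kappa(\Delta)=(\tau/\Delta)^{d/2}$. Bound $U(\gamma_{t_i})$ by $1$ whenever $\Delta_i\leq\tau$, and apply Proposition~\ref{prop:kpoint} to the remaining times. Deleting times only lengthens the gap before a remaining one, and $\kappa$ is decreasing. So the integrand is at most $\prod_{i\leq k}\min\{1,(\tau/\Delta_i)^{d/2}\}$. Since
\[
\int_0^\infty\min\{1,(\tau/\Delta)^{d/2}\}\,d\Delta=\frac{d\,\tau}{d-2}=\frac1{\e_0}\ ,
\]
the $k$-th term is at most $(\e/\e_0)^k$. This proves Theorem~\ref{thm:brownian}. \qed

\section{Proof of $\e_c>0$ at zero temperature}\label{sec:zero}

Throughout this section Assumptions~\ref{as:V} and~\ref{as:weights} are in force. We write $\Pro_\Pi$ and $\E_\Pi$ for probability and expectation given the layers. The first lemma records the cost of raising weights.

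\begin{lemma}\label{lem:raise}
Given the layers, fix finitely many distinct sites, with weights $\omega_j$, and numbers $b_j\in[0,1]$. Let $\omega^+$ be the configuration in which each $\omega_j$ is replaced by $\omega_j+b_j$. For measurable $\Phi\geq0$,
\begin{align}
\E_\Pi\Big[\Phi(\omega^+)\prod_je^{-Kb_j(1+|\omega_j|)}\Big]&\leq\E_\Pi\,\Phi(\omega)\ ,\label{eq:raise1}\\
\E_\Pi\,\Phi(\omega^+)&\leq\E_\Pi\Big[\Phi(\omega)\prod_je^{Kb_j(2+|\omega_j|)}\Big]\ .\label{eq:raise2}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{eq:raise1}, use \eqref{eq:density} and change variables in each of the raised weights. For \eqref{eq:raise2}, apply \eqref{eq:raise1} to $\Phi(\omega)\prod_je^{Kb_j(2+|\omega_j|)}$ and note that $2+|u+b|\geq1+|u|$.
\end{proof}

\subsection{Upper bound on the $k$-point density of $\gamma^0$}

We keep the notation of Section~\ref{sec:kpoint} for a free endpoint. Let $v_d$ be the volume of the unit ball of $\R^d$.

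\begin{proposition}\label{prop:kpointzero}
Let $b\in(0,1]$ and $h(u)=e^{-Kb(1+|u|)}$. For every Borel set $E\subseteq\R^{dk}$,
\[
\E\Big[\one_E(X(\gamma^0))\prod_{i=1}^kh\big(\omega(t_i,\gamma^0_{t_i})\big)\Big]\leq|E|\prod_{i=1}^k\frac1{v_d}\Big(\frac{6A}{b\Delta_i}\Big)^{d/2}\ .
\]
\end{proposition}

\begin{proof}
Divide time into the blocks $I_i=\{t_{i-1}+1,\ldots,t_i\}$, $1\leq i\leq k+1$. The last one may be empty. For any path, admissible or not, put
\[
\cV_i(\gamma)=\sum_{t\in I_i}V(\gamma_t-\gamma_{t-1})\ ,\qquad p_i(\gamma)=\frac1A\sum_{t\in I_i}\nabla V(\gamma_t-\gamma_{t-1})\ .
\]
For $i\leq k$ and $u\in\R^d$ let $|u|_i^2=A|u|^2/\Delta_i$, so that $\|y\|^2=\sum_{i\leq k}|\hat y_i|_i^2$. For $y\in\R^{dk}$ and admissible $\gamma$ define
\[
H_y(\gamma)=\sum_{t=1}^n\omega(t,\gamma_t)-\cV(\gamma-Ly)\ .
\]
This is the energy of $\gamma-Ly$ in the displaced environment, in which layer $t$ is translated by $-(Ly)_t$ together with its weights. For fixed $y$, the displaced environment has the same law as the original one.

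\medskip\noindent\emph{Step 1: the auxiliary energy.} Fix $a\in\R^{dk}$. For a path $\gamma$, let $w=X(\gamma)-a$ and define, for $i\leq k$,
\[
\widetilde\cV_i(\gamma)=\cV_i(\gamma-Lw)-|\hat w_i|_i^2+\tfrac12|p_i(\gamma-Lw)+2\hat w_i|_i^2\ .
\]
Since $\hat w_i=\gamma_{t_i}-\gamma_{t_{i-1}}-\hat a_i$, this depends only on the steps of $\gamma$ in block $i$. For $y\in\R^{dk}$, the same is true of
\[
D_i^y(\gamma)=\widetilde\cV_i(\gamma)-\cV_i(\gamma-Ly)+|\hat y_i|_i^2\ .
\]
Apply Lemma~\ref{lem:square} on $\R^d$, with norm $|\cdot|_i$, with $p=p_i(\gamma-Lw)$, and with
\[
\psi(v)=\sum_{t\in I_i}V\Big(\gamma_t-\gamma_{t-1}+\frac{v-\hat w_i}{\Delta_i}\Big)\ .
\]
As $\psi(0)=\cV_i(\gamma-Lw)$ and $\psi(\hat w_i-\hat y_i)=\cV_i(\gamma-Ly)$, we find that
\begin{equation}\label{eq:Dpositive}
D_i^y(\gamma)\geq0\qquad\text{for all }y,\ \gamma\ .
\end{equation}
Directly from the definitions,
\begin{equation}\label{eq:Dexact}
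D_i^y(\gamma)=\tfrac12|p_i(\gamma-Ly)+2\hat y_i|_i^2\qquad\text{if }y=X(\gamma)-a\ .
\end{equation}
The auxiliary energy of an admissible path is
\begin{equation}\label{eq:Htilde}
\widetilde H(\gamma):=\sum_{t=1}^n\omega(t,\gamma_t)-\sum_{i=1}^k\widetilde\cV_i(\gamma)-\cV_{k+1}(\gamma)=H_y(\gamma)-\sum_{i=1}^kD_i^y(\gamma)+\|y\|^2\ ,
\end{equation}
where the second equality holds for every $y$. Taking $y=0$ shows that $\widetilde H\leq H\leq T_n^0$.

For $x\in\Pi_{t_1}\times\cdots\times\Pi_{t_k}$, let $G(x)$ be the supremum of $\widetilde H$ over admissible paths with trace $x$. It is finite. Say that $x$ \emph{wins} if $G(x)>G(x')$ for all $x'\neq x$. At most one trace wins. Say that $x$ is \emph{good for $a$} if, with $y=x-a$, the energy $H_y$ has a unique maximizer $\gamma$, the trace of $\gamma$ is $x$, and $D_i^y(\gamma)\leq b/3$ for all $i\leq k$.

\medskip\noindent\emph{Step 2: a good trace wins once its $k$ weights $\omega(t_i,x_i)$ are raised by $b$.} Let $x$ be good, with $y$ and $\gamma$ as above. Let $\gamma'$ be admissible with trace $x'\neq x$, and put $J=\{i:x_i'\neq x_i\}$. Call block $i$ \emph{affected} if $i\in J$ or $i-1\in J$. At most $2|J|$ blocks are affected.

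The paths $\gamma$ and $\gamma'$ agree at every time $t_i$ that separates an affected block from an unaffected one. We can therefore form two admissible paths. The path $\gamma''$ follows $\gamma$ in the affected blocks and $\gamma'$ in the others, and the path $\gamma'''$ does the opposite. The trace of $\gamma''$ is $x$. Because $H_y$ is a sum over blocks,
\[
H_y(\gamma'')+H_y(\gamma''')=H_y(\gamma)+H_y(\gamma')\ .
\]
Since $\gamma$ is the maximizer, it follows that $H_y(\gamma'')\geq H_y(\gamma')$. In an unaffected block $i\leq k$ we have $D_i^y(\gamma'')=D_i^y(\gamma')$. In an affected one, $D_i^y(\gamma'')=D_i^y(\gamma)\leq b/3$, while $D_i^y(\gamma')\geq0$ by \eqref{eq:Dpositive}. So \eqref{eq:Htilde} gives
\[
\widetilde H(\gamma'')\geq\widetilde H(\gamma')-\tfrac23b|J|\ .
\]
Raising the weights adds $bk$ to $\widetilde H(\gamma'')$ and $b(k-|J|)$ to $\widetilde H(\gamma')$. After the raise we thus have $G(x)\geq\widetilde H(\gamma')+b/3$ for every such $\gamma'$, and $x$ wins.

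\medskip\noindent\emph{Step 3: averaging over $a$.} Write $h_x=\prod_{i\leq k}h(\omega(t_i,x_i))$. By Step 2 and \eqref{eq:raise1},
\[
\E_\Pi\big[h_x\one\{x\text{ is good for }a\}\big]\leq\Pro_\Pi(x\text{ wins})\ .
\]
The right side sums over $x$ to at most $1$. Average over the layers, integrate over $a\in E$, and for each $x$ substitute $y=x-a$. This gives
\[
|E|\geq\int_{\R^{dk}}\E\sum_x\one_E(x-y)\,h_x\,\one\{x\text{ is good for }x-y\}\,dy\ .
\]
For fixed $y$, the energy $H_y$ almost surely has a unique maximizer $\gamma$, and only $x=X(\gamma)$ can contribute to the sum. The path $\gamma-Ly$, together with the weights along $\gamma$, has the law of $\gamma^0$ together with the weights along $\gamma^0$. Using \eqref{eq:Dexact}, we get
\[
|E|\geq\int_{\R^{dk}}\E\Big[\one_E(X(\gamma^0))\,h_{X(\gamma^0)}\prod_{i=1}^k\one\big\{\tfrac12|p_i(\gamma^0)+2\hat y_i|_i^2\leq b/3\big\}\Big]dy\ .
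\]
The map $y\mapsto\hat y$ preserves volume, and the $i$-th indicator confines $\hat y_i$ to a ball of radius $(b\Delta_i/(6A))^{1/2}$. Integrating in $y$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:zero}}

Let $0\leq\e\leq s\leq1$, and write $N_B(\gamma)=\#\{1\leq t\leq n:\gamma_t\in B\}$. We first compare $\gamma^\e$ with $\gamma^0$.

Condition on the layers, fix an admissible path $\gamma$, and raise each $\omega(t,\gamma_t)$ by $\e U(\gamma_t)$. The energy $H$ of $\gamma$ increases by $\e N(\gamma)$, and that of any other path $\gamma'$ increases by at most $\e N(\gamma')$. So if $\gamma^\e=\gamma$ before the raise, then $\gamma^0=\gamma$ after it. By \eqref{eq:raise2},
\[
\Pro_\Pi(\gamma^\e=\gamma)\leq\E_\Pi\Big[\one\{\gamma^0=\gamma\}\prod_{t\geq1:\,\gamma_t\in B}e^{Ks(2+|\omega(t,\gamma_t)|)}\Big]\ .
\]
Multiply by $e^{sN_B(\gamma)}$, sum over the countably many admissible paths, and average over the layers. With $q_s(u)=e^{s+Ks(2+|u|)}-1$ and $\omega_t=\omega(t,\gamma_t^0)$, we obtain
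\begin{equation}\label{eq:zeroexpansion}
\E e^{sN_B(\gamma^\e)}\leq\E\prod_{t=1}^n\big(1+\one_B(\gamma_t^0)q_s(\omega_t)\big)=\sum_{k\geq0}\ \sum_{t_1<\cdots<t_k}\E\prod_{i=1}^k\one_B(\gamma_{t_i}^0)q_s(\omega_{t_i})\ .
\end{equation}

Fix $b\in(0,1]$ with $3Kb\leq\theta/2$, and let $h$ be as in Proposition~\ref{prop:kpointzero}. By H\"older's inequality, the last expectation in \eqref{eq:zeroexpansion} is at most
\[
\Big(\E\prod_{i=1}^k\one_B(\gamma_{t_i}^0)h(\omega_{t_i})\Big)^{3/4}\Big(\E\prod_{i=1}^k\one_B(\gamma_{t_i}^0)\frac{q_s(\omega_{t_i})^4}{h(\omega_{t_i})^3}\Big)^{1/4}\ .
\]
Proposition~\ref{prop:kpointzero}, with $E=B^k$, bounds the first expectation by $\prod_iC_1\Delta_i^{-d/2}$, where $C_1=|B|v_d^{-1}(6A/b)^{d/2}$. In the second, bound the $i$-th factor by the sum of $q_s^4/h^3$ over the weights of all points of $\Pi_{t_i}\cap B$. These sums are independent, each with mean
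\[
m_s=\rho\,|B|\;\E\big[q_s(\omega)^4h(\omega)^{-3}\big]\ .
\]
By our choice of $b$ and dominated convergence, $m_s\to0$ as $s\to0$. Since $3d/8>1$, summing over the gaps in \eqref{eq:zeroexpansion} gives
\[
\E e^{sN_B(\gamma^\e)}\leq\sum_{k\geq0}\big(C_1^{3/4}\,m_s^{1/4}\,\zeta(3d/8)\big)^k\ .
\]
The right side does not depend on $n$ or $\e$, and it is at most $2$ for small $s$. Finally,
\[
0\leq T_n^\e-T_n^0\leq\e N(\gamma^\e)\leq sN_B(\gamma^\e)\ ,
\]
which gives the second bound of the theorem. \qed

\appendix

\section{Proof of Proposition~\ref{prop:strong}}\label{app}

Let $U\geq u>0$ on a ball $B_0$ centered at the origin. Below, $C$ does not depend on $n$ or $\e$.

In cases 1 and 2, Jensen's inequality gives $\E F_n^0\leq\log\E Z_n^0\leq Cn$. For a lower bound on $F_n^\e$, keep only the paths that stay in $B_0$. They have $N\geq un$, and their mass under $e^{-\cV(\gamma)}d\gamma$ or $\mathsf W$ is at least $e^{-Cn}$. Apply Jensen's inequality to the normalized restriction of that measure and then average over the environment. This gives $\E F_n^\e\geq(\e u-C)n$.

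In case 3, \eqref{eq:finite} and Jensen's inequality give $\E T_n^0\leq Cn$. Let $\gamma_t$ be a point of $\Pi_t$ nearest to the origin, chosen without looking at the weights. Assumption~\ref{as:V} implies that $V(v)\leq C(1+|v|^2)$, so $\E H(\gamma)\geq-Cn$. Also $\E N(\gamma)\geq un\,\Pro(\Pi_1\cap B_0\neq\varnothing)$, and this probability is positive.

In all three cases $g(\e)\geq c\e-C$ for some $c>0$, and therefore $\e_c<\infty$. \qed

\end{document}
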